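\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Tr}{\operatorname{Tr}}

\title{Exact Fourier Decay of Self-similar Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 42A38, 28A80}
\keywords{self-similar measure, Fourier decay, distribution modulo 1,
Pascal graph, random walk, height}

\begin{document}

\begin{abstract}
Let $\mu$ be a nonatomic self-similar measure on the line whose
contraction ratios are algebraic and generate a multiplicative group of
rank $d\ge2$. Then $\hat\mu(\xi)=O((\log|\xi|)^{-(d-1)/2})$, and for each
$d$ this order is attained. For two maps with ratios $1/2$ and $1/3$ the
exact rate is $(\log|\xi|)^{-1/2}$, so there is no power decay.
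\end{abstract}

\maketitle

\section{Introduction}

The \emph{self-similar measure} determined by contractions
$f_i(y)=r_iy+t_i$ of the line ($0<|r_i|<1$, $i=1,\dots,m$) and positive
weights $p_i$ with sum $1$ is the probability measure $\mu$ satisfying
$\mu=\sum p_i\,f_i\mu$. We assume that the maps have no common fixed
point, and we write $e(y)=e^{2\pi iy}$,
\[
\hat\mu(\xi)=\int e(\xi y)\,d\mu(y),\qquad
\Phi(X)=\sup_{|\xi|\ge X}|\hat\mu(\xi)| .
\]
Let $d$ be the rank of the multiplicative group $\Gamma$ generated by the
numbers $\lambda_i=1/|r_i|$. If $d=1$, whether $\Phi(X)\to0$ is a matter
of Pisot numbers (see \cite{Er39,Sal,Br,VY}). If $d\ge2$, Li and Sahlsten
\cite{LS} proved that $\Phi(X)\to0$, and that $\Phi(X)=O((\log X)^{-c})$
for some $c>0$ when some $\log\lambda_i/\log\lambda_j$ is irrational and
not a Liouville number; see \cite{VY,ARW,BKS} for other proofs and
extensions. Linear forms in logarithms make this applicable to algebraic
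ratios, with a small exponent $c$. Solomyak \cite{So} obtained power decay,
$\Phi(X)=O(X^{-c})$, for all vectors of positive ratios outside a set of
Hausdorff dimension zero, but his method does not decide any given case.
In the other direction, specially constructed parameters can make the
decay arbitrarily slow \cite{BB}. This leaves the problem of finding the
true rate for given ratios, and in particular of deciding whether the
logarithmic bound can be improved to a power (see the survey \cite{Sah}).
The simplest instance is the pair of maps $y/2$ and $(y+2)/3$.

We solve the problem for this pair and for a large class of others. First
we show that for all algebraic ratios, with any weights and translations,
\[
\Phi(X)=O\bigl((\log X)^{-(d-1)/2}\bigr)
\]
(Theorem \ref{upper}). Then we prove a matching lower bound under a
condition of Pisot type (Theorem \ref{lower}). It holds, for example,
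whenever the $\lambda_i$ are integers with $\sum1/\lambda_i<1$ and the
$t_i$ are rational. Thus $\Phi(X)\asymp(\log X)^{-1/2}$ for the pair above,
whatever the weights. When one of the inequalities in the condition is
reversed, $\Phi$ decays faster than every power of $\log X$
(Theorem \ref{fast}); in that case we do not determine the exact rate. The
condition involves the weights, so both kinds of behavior can occur on one
Cantor set.

Our approach comes from the work of Adams and Petersen \cite{AP} on
multiples of binomial coefficients along a random path in the Pascal
graph. They use the triangular `voids' in which these multiples vanish
modulo 1, control the passage of a path through the voids by one estimate
that is multiplied over all scales, and then pass from rational parameters
to a dense $G_\delta$. For the ratios $1/2$ and $1/3$, $\hat\mu(\xi)$ is an
average over the same random paths, with the number $\xi2^{-k}3^{k-n}$ at
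the vertex $(n,k)$. The vertices at which this number is nearly an integer
again form triangular voids, and cancellation occurs whenever a path
changes voids. We show that in effect only boundedly many exits from a
void escape heavy cancellation, and a path of length $n$ finds a given
exit with probability $O(n^{-1/2})$.

Several of the tools are well known. Following nearest integers along an
orbit goes back to Pisot, Erd\H os and Kahane \cite{Sal,Er40,Ka}.
Estimating $\hat\mu$ by a random walk, with cancellation between maps of
equal ratio, is in the line of \cite{LS,So,VY}, and the use of a second
expanding absolute value in Theorem \ref{fast} follows \cite{BS}. The
frequencies $2^a3^b$ are natural ones to test, and we claim no priority for
the bare failure of power decay for the pair above, which may have been
observed independently. Our concern is the exact order.

\section{Exits from a void}

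In this section we define the voids and count the points from which a
path can leave one of them and afterwards change voids only rarely. From
now on the $r_i$ are algebraic, $d\ge2$, and
$K=\Q(r_1,\dots,r_m)\subset\R$ has degree $D$. The letters $c,C$ denote
positive constants that depend on the maps and weights and may change from
line to line.

For a place $v$ of $K$, let $|\cdot|_v$ extend the usual real or $p$-adic
absolute value of $\Q$, and let $v_0$ be the place given by the inclusion
$K\subset\R$. The Weil height
$h(b)=D^{-1}\sum_v[K_v:\Q_v]\log^+|b|_v$ satisfies
$h(bb')\le h(b)+h(b')$ and $h(b+b')\le h(b)+h(b')+\log2$. For $b\ne0$ we
have $h(1/b)=h(b)$ and Liouville's inequality
\begin{equation}\label{liou}
e^{-Dh(b)}\le|b|_v\le e^{Dh(b)} .
\end{equation}
By the theorems of Kronecker and Northcott, on $\Gamma\cong\Z^d$ the height
is the restriction of a norm on $\R^d$. (See \cite[Chapter 1]{BG}.)

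For a word $W=i_1\dots i_n$ write
$f_W(y)=f_{i_1}\circ\dots\circ f_{i_n}(y)=r_Wy+t_W$,
$\lambda_W=1/|r_W|$ and $p_W=p_{i_1}\cdots p_{i_n}$. We may suppose that
$f_1$ and $f_2$ have different fixed points, so that $t_{12}\ne t_{21}$.
After a dilation, $t_{12}-t_{21}=r_1r_2$; if all the translations were in
$K$, they still are. Since $K=\Q[\lambda_1,\dots,\lambda_m]$, there are
words $U_1,\dots,U_D$ for which the numbers $\beta_k=\lambda_{U_k}$ form a
basis of $K$ over $\Q$. Pad the words $12U_k$ and $21U_k$ on the left with
$1$'s to a common length $N$. Now replace the system by its $N$'th iterate,
keeping $K$ and $\Gamma$. This does not change $\mu$, the new $\lambda_i$
generate a subgroup of $\Gamma$ of rank $d$, and for each $k\le D$ there
are indices $i,i'$ with
\begin{equation}\label{pairs}
r_i=r_{i'},\qquad p_i=p_{i'},\qquad \lambda_i|t_i-t_{i'}|=\beta_k .
\end{equation}
Put $\lambda_*=\min\lambda_i>1$ and $\Lambda=\max\lambda_i$.

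For $y>0$ let $\delta(y)$ be the largest of the distances from
$\beta_1y,\dots,\beta_Dy$ to $\Z$. Define $\alpha(y)\in K$ by
\[
\Tr(\beta_k\alpha(y))=\lfloor\beta_ky+1/2\rfloor,\qquad k=1,\dots,D .
\]
(If $K=\Q$ and $\beta_1=1$, this is just the integer nearest to $y$.) It
lies in the lattice
$M=\{b\in K:\Tr(\beta_kb)\in\Z\text{ for all }k\}$. The matrix
$(\sigma\beta_k)$, where $\sigma$ runs over the embeddings of $K$ in
$\mathbb C$, is invertible. Hence
\begin{equation}\label{near}
|\alpha(y)-y|\le C\delta(y),\qquad
|\sigma\alpha(y)|\le C\delta(y)\quad(\sigma\ne\mathrm{id}).
\end{equation}
In particular $|\alpha(y)|_v\le C_v$ for all $y$ and all $v\ne v_0$, with
$C_v=1$ for all but finitely many $v$.

An \emph{array} is a coset $x\Gamma$, $x>0$, with the distance $h(y/z)$.
Two points $y,z$ of an array belong to the same \emph{void} if
$\alpha(y)/y=\alpha(z)/z$. The voids partition the array, and some may be
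single points. For a void $V$ and any point $y$ of the array put
\[
\alpha_V(y)=(y/z)\,\alpha(z)\in K\qquad(z\in V).
\]
Thus $y\in V$ if and only if $\alpha_V(y)=\alpha(y)$. A \emph{path} of
length $n$ is a sequence $y_0,\dots,y_n$ in which each $y_{t+1}/y_t$ is one
of the $\lambda_i$. A step whose endpoints lie in different voids is a
\emph{break}.

\begin{lemma}\label{basic}
{\rm(a)} There is $\delta_0>0$ such that every break has an endpoint $y$
with $\delta(y)\ge\delta_0$.

{\rm(b)} If $z\in V$, then for every $y$ in the array
\[
|\alpha_V(y)-y|\le Cy/z,\qquad h(\alpha_V(y)-\alpha(y))\le h(y/z)+C .
\]
\end{lemma}

\begin{proof}
(a) If $y,\lambda_iy$ is a break, then
$\alpha(\lambda_iy)-\lambda_i\alpha(y)$ is a nonzero element of the lattice
$M+\lambda_iM$, so one of its conjugates has modulus at least $c$. By
\eqref{near}, all its conjugates are $O(\delta(y)+\delta(\lambda_iy))$.

(b) The first inequality follows from \eqref{near} at $z$. Together with
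the bounds at the other places, it gives
$|\alpha_V(y)-\alpha(y)|_v\le C'_v\max(1,|y/z|_v)$ for every $v$, with
$C_v'=1$ for all but finitely many $v$. This implies the second inequality.
\end{proof}

Fix a power of two $Q\ge2$ with $Q\ge8\max h(\lambda_i)$ and
$Q\log\lambda_*\ge7D$, and then a large integer $j_0$ with
$2^{j_0}\ge2Q$. The \emph{scales} of a path of length $n$ are the integers
$j\ge j_0$ with $2Q2^j\le n$. Writing $T=2^j$, we say that a void $V$
\emph{spans} the scale $j$ if the path visits $V$ at some time in
$[T/(2Q),T/Q]$ and also at some time in $[QT,2QT]$. If no void spans $j$,
the path is \emph{cut} at $j$. In that case it has a break in the
\emph{window} $[T/(2Q),2QT]$. Each step belongs to at most
$g=\log_2(4Q^2)$ windows, and the window of $j+g$ begins where that of $j$
ends.

Suppose that $V$ spans $j$ for a path starting at $y$. Apply the height
bound of Lemma \ref{basic}(b) to the early visit and the other bound to the
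late visit. Since $j_0$ is large, we get
\begin{equation}\label{span}
h(\alpha_V(y)-\alpha(y))\le T/4,\qquad |\alpha_V(y)-y|\le e^{-6DT}.
\end{equation}
These two estimates yield a gap principle, from which the count of exits
will follow.

\begin{lemma}\label{gap}
Let $y$ and $y'$ lie in the same void $U$. Suppose that each is the start
of a path for which the scale $j$ is spanned by a void other than $U$. Then
$h(y'/y)\notin[2^j,2^{j+1})$.
\end{lemma}

\begin{proof}
Put $\gamma=y'/y$ and $T=2^j$, and suppose that $T\le h(\gamma)<2T$. Let
$V,V'$ be the spanning voids. The numbers $b=\alpha_V(y)-\alpha(y)$ and
$b'=\alpha_{V'}(y')-\alpha(y')$ are nonzero, because $V,V'\ne U$, and they
have height at most $T/4$. Hence $\gamma\ne b'/b$. Therefore $\gamma b-b'$
is nonzero and has height at most $3T$, so that
$|\gamma b-b'|\ge e^{-3DT}$ by \eqref{liou}. On the other hand
$\alpha(y')=\gamma\alpha(y)$, and so \eqref{span} and \eqref{liou} give
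\[
|\gamma b-b'|=|\gamma\alpha_V(y)-\alpha_{V'}(y')|
\le(\gamma+1)e^{-6DT}\le2e^{-4DT}.
\]
This is a contradiction.
\end{proof}

\begin{proposition}\label{count}
Let $E$ be a subset of a void $U$ with diameter at most $Bn$, and let $J$
be a set of scales. Suppose that each point of $E$ is the start of a path
of length $n$ all of whose scales outside $J$ are spanned by voids other
than $U$. Then
\[
|E|\le C_B\,C_1^{|J|},
\]
where $C_1$ depends only on the system and $C_B$ also on $B$.
\end{proposition}

\begin{proof}
Since $h$ is a norm, there is $C_1$ such that any set of diameter less than
$2R$ can be divided into $C_1$ sets of diameter less than $R$. By
Lemma \ref{gap}, a distance between points of $E$ is either less than
$2^{j_0}$, or lies in $[2^j,2^{j+1})$ with $j\in J$, or lies in one of the
$O_B(1)$ such ranges with $n/(2Q)<2^j\le Bn$. Go through these ranges from
the largest to the smallest, each time dividing every piece of $E$ into
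$C_1$ pieces. The final pieces have diameter less than $2^{j_0}$, and hence
boundedly many points.
\end{proof}

\section{Changes of void along a random path}

We now bound $\hat\mu$ in terms of a random path that risks being killed
at each break. A single break costs only a constant factor. The theorem of
this section says that being cut at scale $j$ costs a power of $2^{-j}$:
the path must either make many breaks or find one of the few exits counted
above.

For a signed ratio $\rho$ put $A_\rho(x)=\sum_{i:\,r_i=\rho}p_ie(xt_i)$,
and for $\lambda\in\{\lambda_i\}$ put
\[
q(y,\lambda)=|A_{1/\lambda}(\lambda y)|+|A_{-1/\lambda}(\lambda y)| .
\]
Let $P_y$ be the law of the Markov chain that starts at $y$, moves from $z$
to $\lambda z$ with probability $q(z,\lambda)$, and dies with the remaining
probability. No path is more likely for this chain than for the \emph{free
walk}, which multiplies by $\lambda_i$ with probability $p_i$.

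The two terms singled out in \eqref{pairs} have a sum of modulus
$2p_i|\cos\pi\beta_kz|$, so the chain dies at $z$ with probability at least
$c\delta(z)^2$. By Lemma \ref{basic}(a), a path with $k$ breaks has left at
least $k/2-1$ points with $\delta\ge\delta_0$. Thus, uniformly in $y$,
\begin{equation}\label{breaks}
P_y(\text{the chain makes at least $k$ breaks})\le Ce^{-ck}.
\end{equation}

\begin{lemma}\label{fourier}
Let $\mathcal W$ be a finite set of words, membership in which depends only
on the sequence of ratios of the letters. Then for $\xi>0$
\[
\Bigl|\sum_{W\in\mathcal W}p_W\widehat{f_W\mu}(\xi)\Bigr|
\le\sum_{\gamma\in\{\lambda_W:\,W\in\mathcal W\}}
P_{\xi/\gamma}(\text{the chain hits }\xi).
\]
\end{lemma}

\begin{proof}
The words with ratio sequence $\rho_1,\dots,\rho_k$ contribute
\[
\hat\mu(\xi\rho_1\cdots\rho_k)
\prod_{l=1}^kA_{\rho_l}(\xi\rho_1\cdots\rho_{l-1}).
\]
Take absolute values, use $|\hat\mu|\le1$ and $|A_\rho(-x)|=|A_\rho(x)|$,
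and sum over all signs of the $\rho_l$. With
$x_l=\xi|\rho_1\cdots\rho_l|$, the resulting bound is
$\prod_lq(x_l,1/|\rho_l|)$. This is the probability that the chain started
at $x_k$ follows the path $x_k,x_{k-1},\dots,x_0=\xi$. Different paths from
$x_k$ to $\xi$ are disjoint events, since paths are strictly increasing.
\end{proof}

The next estimate is a standard one from renewal theory. We include a
proof, since we need it without any aperiodicity assumption.

\begin{lemma}\label{green}
For $\gamma\ge2$, the free walk started at $y$ hits $\gamma y$ with
probability at most $C(\log\gamma)^{-(d-1)/2}$. The same is therefore true
of the chain.
\end{lemma}

\begin{proof}
Take $y=1$ and run the walk in continuous time:
$S_t=\prod\lambda_i^{N_i(t)}$, with independent Poisson processes $N_i$ of
rates $p_i$. The probability in question is
$\int_0^\infty P(S_t=\gamma)\,dt$. Choose $d$ multiplicatively independent
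$\lambda_i$ and condition on the other $N_i$. This shows that every atom of
$S_t$ has mass at most $Ct^{-d/2}$.

Put $\ell=\log\gamma$ and $\chi=\sum p_i\log\lambda_i$. If $S_t=\gamma$,
then the increment of $\log S$ over one half of $[0,t]$ differs from its
mean by at least $|\ell-\chi t|/2$, and it determines the increment over
the other half. By independence and Chebyshev's inequality,
\[
P(S_t=\gamma)\le Ct^{-d/2}\min\bigl(1,\,t/(\ell-\chi t)^2\bigr).
\]
The integral of this over $t\ge\ell/(2\chi)$ is $O(\ell^{-(d-1)/2})$. For
smaller $t$, Chernoff's inequality gives
$P(S_t=\gamma)\le P(\log S_{\ell/(2\chi)}\ge\ell)\le e^{-c\ell}$.
\end{proof}

\begin{theorem}\label{cuts}
For every $y>0$, every $n$, and every set $J$ of scales of paths of length
$n$,
\[
P_y(\text{alive at time $n$ and cut at every }j\in J)
\le\prod_{j\in J}C2^{-cj}.
\]
\end{theorem}

\begin{proof}
First consider a single scale $j$, which we may assume to be large. Put
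$T=2^j$ and condition on the chain up to time $\tau_0=T/(2Q)$. We claim
that the probability of being alive at time $2QT$ and cut at $j$ is at most
$C2^{-cj}$. Let $\epsilon>0$ be a small constant. By \eqref{breaks}, we
need only consider paths with fewer than $\epsilon j$ breaks in the window
of $j$. Let $\tau_i$ be the time just after the $i$'th of these breaks;
this is a stopping time.

The breaks divide the times in $[T/(2Q),T/Q]$ into at most $\epsilon j+1$
runs. One run therefore lasts at least $\sqrt T$ steps. It begins at some
$\tau_i$ with $0\le i\le\epsilon j$, at a point $z$ of a void $U$. Since
the path is cut at $j$, it does not visit $U$ during $[QT,2QT]$. Its last
visit to $U$ up to time $2QT$ thus occurs at a time in
$[\tau_i+\sqrt T,QT)$. The point $z'$ of this visit has the following
properties:
\begin{enumerate}
\item[(i)] $z'\in U$, $z'/z\ge\lambda_*^{\sqrt T}$, and
$h(z'/z)\le QT\max_lh(\lambda_l)$;
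\item[(ii)] some path of length $QT$ from $z'$ has fewer than $\epsilon j$
breaks and is outside $U$ at all positive times.
\end{enumerate}
The set $E(z)$ of all points with these properties is determined by $z$.

A path as in (ii) has fewer than $j$ scales. It is cut at no more than
$g\epsilon j$ of them, and the rest are spanned by voids other than $U$.
Sort the points of $E(z)$ according to the set of cut scales and apply
Proposition \ref{count}. If $\epsilon$ is small enough, we find
\[
|E(z)|\le C\sum_{k\le g\epsilon j}\binom jkC_1^k\le CT^{1/8}.
\]
By (i) and Lemma \ref{green}, the chain started at $z$ hits a given point
of $E(z)$ with probability at most $CT^{-1/4}$; here we use $d\ge2$. Apply
the strong Markov property at $\tau_i$ and sum over $i$. The total
probability is at most $CjT^{-1/8}$, which proves the claim.

Now divide $J$ into its residue classes modulo $g$. The windows of the
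scales in one class have no step in common. By the claim and the Markov
property, the probability in the theorem is at most the product of
$C2^{-cj}$ over any one class. The geometric mean of these $g$ bounds has
the required form.
\end{proof}

\section{Main result: the rate of decay}

We now combine the two preceding sections. Each cut scale multiplies the
number of possible exits by a constant, but it multiplies the probability
by a term of a convergent series.

\begin{theorem}\label{upper}
Let $\mu$ be a self-similar measure on $\R$ whose maps have no common fixed
point and whose ratios are algebraic and generate a group of rank $d\ge2$.
Then
\[
|\hat\mu(\xi)|\le C(\log|\xi|)^{-(d-1)/2}\qquad(|\xi|\ge2).
\]
\end{theorem}

\begin{proof}
We may take $\xi$ large and positive. Fix $y_*\in(0,1]$ so small that
$\alpha(y)=0$ for $0<y\le y_*$. Let $\mathcal W$ be the set of words $W$
for which $\xi/\lambda_W\le y_*$, while this fails for all proper prefixes
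of $W$. Then $\mu=\sum_{\mathcal W}p_Wf_W\mu$. Put
\[
E=\{\xi/\lambda_W:W\in\mathcal W\}\subset(y_*/\Lambda,\,y_*],\qquad
n=\Bigl\lfloor\frac{\log\xi}{2\log\Lambda}\Bigr\rfloor .
\]
After $n$ steps a path from $E$ is still no larger than $\sqrt\xi$. Lemmas
\ref{fourier} and \ref{green} and the Markov property therefore give
\begin{equation}\label{flux}
|\hat\mu(\xi)|\le C(\log\xi)^{-(d-1)/2}
\sum_{y\in E}P_y(\text{alive at time }n).
\end{equation}
It remains to bound the sum by a constant.

The words in $\mathcal W$ have length $O(n)$, so $E$ has diameter $O(n)$.
Moreover $E$ lies in the single void $U$ of $\xi\Gamma$ on which
$\alpha=0$. This void cannot span a scale of a path from $y\in E$: by
\eqref{span} we would have $y\le\exp(-6D2^{j_0})$, which is false when
$j_0$ is large.

For a set $J$ of scales, let $E_J$ consist of the $y\in E$ from which some
path of length $n$ is cut exactly at the scales in $J$.
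Proposition \ref{count} gives $|E_J|\le CC_1^{|J|}$. Hence, by
Theorem \ref{cuts},
\[
\sum_{y\in E}P_y(\text{alive at time }n)
\le\sum_J|E_J|\prod_{j\in J}C2^{-cj}
\le C\prod_{j\ge j_0}\bigl(1+CC_12^{-cj}\bigr)<\infty .\qedhere
\]
\end{proof}

Whether this order is attained depends on the other places of $K$. Call a
place $v\ne v_0$ \emph{essential} if it is archimedean or if
$|\lambda_i|_v\ne1$ for some $i$. There are finitely many of these. The
\emph{drift} at $v$ is
\[
\chi_v=\sum_ip_i\log|\lambda_i|_v .
\]
Passing to an iterate changes neither the essential places nor the signs of
the drifts.

\begin{theorem}\label{fast}
In the situation of Theorem \ref{upper}, suppose that $\chi_v>0$ at some
essential place $v$. Then
\[
|\hat\mu(\xi)|\le C\exp\bigl(-c(\log\log|\xi|)^2\bigr)\qquad(|\xi|\ge3).
\]
\end{theorem}

\begin{proof}
Choose $Q$ so that also $Q\chi_v\ge D$, and keep the notation of the last
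proof. Consider a path $y_0,\dots,y_n$ from $E$ and its scales $j$ with
$T=2^j\ge\sqrt n$. Suppose that a void $V$ spans one of them. Then
$b=\alpha_V(y_0)$ is nonzero and has height at most $T/4$, so
$|b|_v\ge e^{-DT/4}$. At some time $t\ge QT$ we have
$(y_t/y_0)b=\alpha(y_t)$, and $|\alpha(y_t)|_v\le C_v$. Thus, for large $n$,
\[
\log|y_t/y_0|_v\le DT/4+C\le\chi_vt/2 .
\]
By Hoeffding's inequality for the free walk, the probability that this
happens for some $t\ge\sqrt n$ is at most $Ce^{-c\sqrt n}$.

Otherwise the path is cut at all these scales. By Theorem \ref{cuts}, this
has probability at most $C\exp(-c(\log n)^2)$. Since $|E|=O(n^d)$ and
$n\asymp\log\xi$, the result follows from \eqref{flux}.
\end{proof}

\section{Decay without power decay}

In this section we show that Theorem \ref{upper} is sharp when all the
drifts are negative. Put
\[
\epsilon_n=n^{-(d-1)/2}.
\]
A proportion $\epsilon_n$ of the words that reach size $e^n$ arrive at one
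and the same point $\gamma_n$ of $\Gamma$, and the corresponding pieces of
$\mu$, magnified by $\gamma_n$, line up modulo a lattice. We must show that
the other words do not cancel their contribution. Words that end near
$\gamma_n$ are handled by positivity. For those that end far away we use
the following consequence of the theorem of Baker and W\"ustholz \cite{BW}:
there is $C=C(K,\Gamma)$ such that for $b\in K$ and $\gamma\in\Gamma$ with
$b\gamma\ne1$,
\begin{equation}\label{baker}
|b\gamma-1|\ge\exp\bigl(-C(1+h(b))\log(3+h(\gamma))\bigr).
\end{equation}

\begin{lemma}\label{far}
For every $A\ge1$ there is $H_A$ with the following property. If
$u\in\Gamma\cap[1/\Lambda,\Lambda]$ has height $H\ge H_A$, and $\omega\in K$
is positive with $h(\omega)\le A\log H$, then
\[
P_{\omega u}\bigl(\text{alive at time }\lceil\sqrt H\,\rceil\bigr)
\le H^{-A}.
\]
\end{lemma}

\begin{proof}
Constants here may depend on $A$. Put $y=\omega u$. By \eqref{liou},
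$|\log y|\le C\log H$, and hence $h(\alpha(y))\le C\log H$. Consider the
scales $j$ with $H^{1/4}\le2^j\le H^{1/3}$ of a path of length
$\lceil\sqrt H\,\rceil$ from $y$.

Suppose that consecutive scales $j,\dots,j+l$ in this range are spanned by
voids $V_j,\dots,V_{j+l}$, and put $a_i=\alpha_{V_i}(y)$. By \eqref{span},
$a_i-a_{i+1}$ has height at most $2^i$ and modulus at most
$2\exp(-6D2^i)$, so it vanishes by \eqref{liou}. The common value $a$ of
the $a_i$ satisfies
\[
h(a)\le2^j,\qquad|a-y|\le\exp(-6D2^{j+l}).
\]
Since $h(y)\ge H-A\log H>2^j$, we have $a\ne y$. Now \eqref{baker}, with
$b=a/\omega$ and $\gamma=1/u$, gives $|a-y|\ge\exp(-C2^j\log H)$. It follows
that $2^l\le C\log H$.

Every path is therefore cut at no fewer than $c\log H/\log\log H$ scales in
the range. There are at most $H$ possibilities for the set of these scales.
By Theorem \ref{cuts}, the probability of survival is at most
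$H(CH^{-c})^{c\log H/\log\log H}$, which is less than $H^{-A}$ for large
$H$.
\end{proof}

Let $\mathcal W_n$ be the set of words $W$ for which $\lambda_W>e^n$, while
this fails for all proper prefixes. The weights $p_W$ form a probability
distribution on $\mathcal W_n$. Put $s_W=t_W/r_W$, so that
$f_W(y)=r_W(y+s_W)$.

\begin{lemma}\label{good}
Suppose that all $t_i\in K$ and that $\chi_v<0$ at every essential place.
There is a positive integer $N_0$ such that for each large $n$ one can find
$\gamma_n\in\Gamma$ and a set $\mathcal G_n\subset\mathcal W_n$ of weight at
least $c\epsilon_n$ for which
\[
\lambda_W=\gamma_n,\qquad N_0s_W\in M,\qquad
|\sigma s_W|\le C\quad(\sigma\ne\mathrm{id})
\]
whenever $W\in\mathcal G_n$.
\end{lemma}

\begin{proof}
Choose $W\in\mathcal W_n$ at random. If $W=W'U$ with $U$ a given word, then
$\lambda_{W'}$ lies in $(e^n/\lambda_U,\Lambda e^n/\lambda_U]$, an interval
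which the free walk visits boundedly often. So $W$ ends in $U$ with
probability at most $Cp_U$. Also $s_W$ is the sum of $t_i/r_U$ over the
nonempty suffixes $U$ of $W$, where $i$ is the first letter of $U$.

For an essential place $v$ choose $\theta\in(0,1]$ with
$\sum p_i|\lambda_i|_v^\theta<1$, which is possible because $\chi_v<0$. The
expectation of $|s_W|_v^\theta$ is then at most
\[
C\sum_{k\ge1}\Bigl(\sum_ip_i|\lambda_i|_v^\theta\Bigr)^k\le C .
\]
At the inessential places $v\ne v_0$ we always have
$|s_W|_v\le\max_i|t_i|_v$. By Markov's inequality, with probability at least
$3/4$ the number $s_W$ lies in a fixed fractional ideal and the $\sigma s_W$,
$\sigma\ne\mathrm{id}$, are bounded by a constant. Choose $N_0$ to multiply
this ideal into $M$.

View the free walk in $\Gamma\cong\Z^d$. By Kolmogorov's inequality, with
probability at least $3/4$ it stays within $C\sqrt n$ of its mean during the
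first $\lceil n/\log\lambda_*\rceil+1$ steps. Then $\lambda_W$ lies in the
slab $n<\log\gamma\le n+\log\Lambda$, within $O(\sqrt n)$ of the place where
the line of means crosses it. This region contains $O(n^{(d-1)/2})$ lattice
points, since $d-1$ coordinates leave boundedly many choices for the last.
With probability at least $1/2$ both of our events occur, and the pigeonhole
principle supplies $\gamma_n$.
\end{proof}

\begin{theorem}\label{lower}
In the situation of Theorem \ref{upper}, suppose that all $t_i\in K$ and
that $\chi_v<0$ at every essential place. Suppose also that for some
$\kappa>0$ there are arbitrarily short intervals $I$ with
$\mu(I)\ge|I|^{1-\kappa}>0$. Then
\[
\Phi(X)\asymp(\log X)^{-(d-1)/2}\qquad(X\to\infty).
\]
\end{theorem}

\begin{proof}
Only the lower bound remains to be proved. Fix such an interval $I$, of
small length $\eta$, and put $R=\eta^{-\kappa/(2d)}$. Constants below do not
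depend on $\eta$, and $n$ is large. Call $W\in\mathcal W_n$ \emph{near} if
$h(\lambda_W/\gamma_n)\le R$ and \emph{far} otherwise. Let $\nu$ and $\nu'$
be the sums of the measures $p_W(\gamma_nf_W)\mu$ over the near and the far
words. Then
\[
\hat\mu(\omega\gamma_n)=\hat\nu(\omega)+\hat\nu'(\omega)
\qquad(\omega\in\R),
\]
and by Lemma \ref{green}
\begin{equation}\label{mass}
\nu(\R)\le CR^d\epsilon_n=C\eta^{-\kappa/2}\epsilon_n .
\end{equation}

We first find a frequency at which $\hat\nu$ is large. Define
$\pi:\R\to\R^D/\Z^D$ by $\pi(y)=(N_0\beta_ky)_{k\le D}$. A word
$W\in\mathcal G_n$ is near, it has $\gamma_nf_W(I)=\pm(I+s_W)$, and
\[
N_0\beta_ks_W\equiv-N_0\sum_{\sigma\ne\mathrm{id}}
\sigma(\beta_k)\,\sigma(s_W)\pmod 1 .
\]
So the points $\pi(s_W)$ lie in the image of a fixed bounded subset of a
$(D-1)$-dimensional subspace of $\R^D$. The sets $\pi(\gamma_nf_W(I))$,
$W\in\mathcal G_n$, are therefore together covered by $O(\eta^{1-D})$ cubes
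of side $\eta$. Their union has $\pi\nu$-measure at least
$c\epsilon_n\eta^{1-\kappa}$, so one of the cubes has measure at least
$c\epsilon_n\eta^{D-\kappa}$.

Let $F$ be the product of $D$ Fej\'er kernels of order
$\lfloor1/\eta\rfloor$, centered at the center of this cube. It is
nonnegative, and it is at least $c\eta^{-D}$ on the cube. Its Fourier
coefficients have modulus at most $1$ and vanish unless
$|\mathbf k|_\infty<\lfloor1/\eta\rfloor$. Writing
$\omega_{\mathbf k}=N_0\sum k_l\beta_l$, we obtain
\[
c\eta^{-\kappa}\epsilon_n\le\int F\,d(\pi\nu)
\le\nu(\R)+\sum_{0<|\mathbf k|_\infty<\lfloor1/\eta\rfloor}
|\hat\nu(\omega_{\mathbf k})| .
\]
The sum has at most $(2/\eta)^D$ terms. By \eqref{mass}, if $\eta$ is small
enough, one of these numbers $\omega=\omega_{\mathbf k}$ satisfies
\begin{equation}\label{big}
|\hat\nu(\omega)|\ge\eta^D\epsilon_n .
\end{equation}
It is nonzero because the $\beta_l$ are a basis, and we may take it to be
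positive. Note that $h(\omega)\le\log(1/\eta)+C$.

Next we bound $\hat\nu'(\omega)$. For a far word, $u=\gamma_n/\lambda_W$
lies in $[1/\Lambda,\Lambda]$ and has $R<h(u)\le Cn$. By
Lemma \ref{fourier}, $|\hat\nu'(\omega)|$ is at most the sum over these $u$
of $P_{\omega u}(\text{the chain hits }\omega\gamma_n)$. To hit that point
the chain must survive for $\lceil\sqrt{h(u)}\,\rceil=O(\sqrt n)$ steps,
after which it still has to grow by a factor of at least $e^{n/2}$. Take
$A=d+2d(D+1)/\kappa$. For small $\eta$ we have $R\ge H_A$ and
$h(\omega)\le A\log R$. Lemmas \ref{far} and \ref{green} then give
\[
|\hat\nu'(\omega)|\le C\epsilon_n\sum_{u\in\Gamma,\ h(u)>R}h(u)^{-A}
\le C\epsilon_nR^{d-A}=C\eta^{D+1}\epsilon_n .
\]

Fix $\eta$ so small that this is at most half the bound in \eqref{big}. For
every large $n$ we then have
$|\hat\mu(\omega\gamma_n)|\ge\eta^D\epsilon_n/2$, where $\gamma_n>e^n$ and
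$\omega$ belongs to a fixed finite set of positive numbers. Taking
$n=\lceil\log X\rceil+n_1$, with $n_1$ a sufficiently large fixed integer,
completes the proof.
\end{proof}

The hypothesis on intervals holds if $p_i>|r_i|$ for some $i$, as one sees
by applying powers of $f_i$ to the convex hull of the support. So it is
automatic when $\sum|r_i|<1$. It cannot simply be dropped, because Lebesgue
measure on $[0,1]$ is self-similar with ratios $1/2,1/3,1/6$. If the
$\lambda_i$ are integers, the essential places are the primes dividing them,
and all the drifts are negative. This gives examples of every rank $d\ge2$.

\begin{corollary}\label{two}
Consider two maps with different fixed points and multiplicatively
independent rational ratios, with $|r_1|+|r_2|<1$. For all but finitely
many values of $p_1$, either every drift is negative and
$\Phi(X)\asymp(\log X)^{-1/2}$, or some drift is positive and
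$\Phi(X)=O((\log X)^{-A})$ for every $A$. If $\lambda_1$ and $\lambda_2$ are
integers, the first alternative holds for every $p_1\in(0,1)$.
\end{corollary}

\begin{proof}
An affine change of variable moves the fixed points to $0$ and $1$ and makes
the translations rational. The drift at an essential place is an affine
function of $p_1$ that is not identically zero. Now apply Theorems
\ref{lower} and \ref{fast}.
\end{proof}

For example, for the maps $y/2$ and $(2y+3)/5$ the drift at $5$ is negative
and the drift at $2$ is $(1-2p_1)\log2$. The rate is exactly
$(\log X)^{-1/2}$ when $p_1>1/2$, and it is faster than every power of
$\log X$ when $p_1<1/2$.

Finally, a category argument as in \cite[Section 4]{AP} carries the slow
decay over from rational translations to generic ones.

\begin{corollary}
Fix algebraic ratios with $d\ge2$ and weights such that $\chi_v<0$ at every
essential place and $p_i>|r_i|$ for some $i$. Let $\psi$ be a positive
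function with $\psi(\xi)=o((\log\xi)^{-(d-1)/2})$. Then for a dense
$G_\delta$ set of $(t_1,\dots,t_m)\in\R^m$,
\[
\limsup_{\xi\to\infty}|\hat\mu(\xi)|/\psi(\xi)=\infty .
\]
\end{corollary}

\begin{proof}
For fixed $\xi$, $\hat\mu(\xi)$ is continuous in the translations. Hence the
set $O_n$ of vectors for which $|\hat\mu(\xi)|>n\psi(\xi)$ for some $\xi>n$
is open. It contains $\Q^m$: this follows from Theorem \ref{lower} if there
is no common fixed point, and from $|\hat\mu|=1$ if there is one. The
required set is $\bigcap_nO_n$.
\end{proof}

\section{Questions and Conjectures}

1. \emph{Conjecture}: For the maps $y/2$ and $(2y+3)/5$ with equal weights,
$\Phi(X)\asymp1/\log X$. Here the drift at $2$ vanishes, so the path runs
parallel to a side of the void, and staying inside for $n$ steps should cost
a further factor $n^{-1/2}$. When several drifts vanish, are the exponents
those of random walks in cones?

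\medskip
2. Is there power decay under the hypothesis of Theorem \ref{fast}? Our
proof forces only about $\log n$ breaks on a path of length $n$.

\medskip
3. Does Theorem \ref{upper} hold for transcendental ratios whose logarithms
satisfy a Diophantine condition? One would need a substitute for the heights
in Lemma \ref{gap}.

\medskip
4. Suppose that the $\lambda_i$ are integers, the $t_i$ are rational, and
$\Phi(X)=o((\log X)^{-(d-1)/2})$. By Theorem \ref{lower},
$\mu(I)=O(|I|^{1-\kappa})$ for every $\kappa>0$. Must $\mu$ have a bounded
density?

\end{document}
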